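\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dive}{\mathrm{div}\,}
\newcommand{\sym}{\mathrm{sym}\,}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\H}{\mathcal{H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The optimal rate for the Allen--Cahn system with triple junctions]{The Optimal Rate of Convergence for the Allen--Cahn System with Triple Junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

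\begin{document}

\begin{abstract}
We consider the Allen--Cahn system $\partial_t u=\Delta u-\e^{-2}W'(u)$ with a multi-well potential, near a smooth multiphase mean curvature flow with triple junctions. For suitably prepared data, we prove that the solution stays within $L^1$ distance $O(\e)$ of the sharp flow for as long as that flow is smooth. The order $\e$ is optimal. It improves on the order $\e^{1/2}$ obtained by Fischer and Marveggio, and it answers their question for potentials with quadratic wells and stable one-dimensional connections. The result holds in every dimension and for unequal surface tensions, and it assumes nothing about the two-dimensional profile at a junction. The main step is a diffuse counterpart of the wetting of triple junctions in planar foams: each junction carries a definite energy of order $\e$, and once this is subtracted the energy can be resolved up to $O(\e^2)$.
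\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The Allen--Cahn system
\begin{equation}\label{AC}
\partial_t u=\Delta u-\e^{-2}W'(u)
\end{equation}
is a standard diffuse model for the motion of grain boundaries. For scalar two-well potentials its interfaces converge to mean curvature flow \cite{dMS95,Ilm93}, and the $L^1$ error is of order $\e$, the width of the transition layer \cite{FLS20}. For three or more wells, Bronsard and Reitich \cite{BR93} found by formal asymptotics that the interfaces should move by mean curvature and meet in threes, at angles fixed by the surface tensions. Solutions following a triod were studied in \cite{Sae09}. Convergence to weak solutions was proved by Laux and Simon \cite{LS18} under the hypothesis that the energies converge, and recently by Laux and Takasao \cite{LT26} unconditionally for a class of potentials; see also \cite{DFWW26} for the plane.

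To our knowledge, the best rate of convergence in the presence of junctions is that of Fischer and Marveggio \cite{FM24}. Using the calibrations of \cite{FHLS20,HL21}, they obtained an $L^1$ error of order $\e^{1/2}$ for planar networks and for double bubbles in $\R^3$. Their theorem assumes equal surface tensions and a structural condition on $W$ which excludes $C^2$ potentials with quadratic wells. They point out that a junction in general prevents their relative energy from being $o(\e)$. They expect that the true rate for suitably prepared data is $\e$, and they leave open whether a finer relative energy can prove it \cite[Section 2]{FM24}.

In this article we construct such a relative energy and prove the rate $\e$. The picture of a wetted junction comes from Novack's analysis of wet planar clusters \cite{Nov23}; see also \cite{BM98}. There one minimizes the total perimeter of several chambers while a set of small area is left unassigned and free of charge. For equal weights this set collects at the triple junctions. When the junctions are interior, each one lowers the energy by the same amount, proportional to the diameter of its wet region, and excising the wet regions gives back a dry minimizer \cite[Theorem 1.8, Remark 7.1]{Nov23}. We show that the Allen--Cahn energy behaves in the same way, also far from minimizers. Its wet region has diameter of order $\e$ and contributes $\e\beta$, where $\beta$ depends only on $W$ and on the three phases. This contribution is the obstruction noted in \cite{FM24}, and we subtract it.

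\subsection{Statement of the problem}
Let $\Omega$ be a flat torus of dimension $n\ge2$. We write
\[
e_\e(u)=\frac\e2|\nabla u|^2+\frac{W(u)}{\e},\qquad e=e_1,\qquad J(v)=\int_\R\frac12|v'|^2+W(v).
\]
Let $d_W$ be the length distance of the degenerate metric $2W(u)|du|^2$ on $\R^m$. Our first hypothesis is the following.
\begin{enumerate}[label=(W\arabic*)]
\item $W\in C^{1,1}_{\rm loc}(\R^m;[0,\infty))$ vanishes exactly at $a_1,\dots,a_N$, and $W(u)\ge c|u-a_i|^2$ near $a_i$. There is a closed ball $\K$ centered at $0$, with the wells in its interior, outside which $u\cdot W'(u)\ge0$. The surface tensions $\sigma_{ij}=d_W(a_i,a_j)$ satisfy the strict triangle inequalities.
\end{enumerate}
By a solution of \eqref{AC} we mean the solution with initial datum in $H^1(\Omega;\K)$. It takes values in $\K$ by the maximum principle.

\begin{definition}[Regular flow]\label{def flow}
A \emph{regular flow} is a family of maps $\bar u(\cdot,t):\Omega\to\{a_1,\dots,a_N\}$, $t\in[0,T]$, with the following properties. The jump set $\Gamma(t)\neq\emptyset$ is a finite union of compact embedded hypersurfaces, possibly with boundary, called \emph{sheets}. The sheets are smooth in space and time and are disjoint away from their boundaries. Each separates two fixed phases $i\ne j$, has tension $\sigma=\sigma_{ij}$, and has normal velocity equal to its mean curvature. The union $\Sigma(t)$ of their boundaries is a closed $(n-2)$-manifold. Along each component of $\Sigma(t)$ exactly three sheets and three distinct phases meet, and the three inner conormals, weighted by $\sigma$, sum to zero.
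\end{definition}

For the existence of such flows see \cite{BR93,DGK14}. We fix one, and make two hypotheses on the pairs and triples of phases that occur in it.
\begin{enumerate}[label=(W\arabic*),start=2]
\item If a sheet separates the phases $i$ and $j$, there is a path $\zeta_{ij}:\R\to\R^m$ from $a_i$ to $a_j$ with $J(\zeta_{ij})=\sigma_{ij}$, and every path $v$ from $a_i$ to $a_j$ satisfies
\[
J(v)-\sigma_{ij}\ge c\min\Big\{1,\ \min_{h\in\R}\|v-\zeta_{ij}(\cdot-h)\|_{H^1(\R)}^2\Big\}.
\]
\item If the phases $i,j,k$ meet along $\Sigma$, there are $q_1,\dots,q_N\in\R^2$ such that $|q_l-q_{l'}|=\sigma_{ll'}$ for $l,l'\in\{i,j,k\}$, and $|q_l-q_{l'}|<\sigma_{ll'}$ for all other pairs $l\ne l'$.
\end{enumerate}
For $W\in C^2$, (W2) holds whenever the minimal connection is unique and nondegenerate (Lemma \ref{criterion}). Condition (W3) is the paired calibration condition of \cite{LM94}, and it prevents a fourth phase from nucleating at a junction. It is automatic if $N=3$. It also holds if all tensions are equal, as one sees by placing the remaining $q_l$ at the centroid. The potential $\frac12|u^3-1|^2$ on $\mathbb{C}$ satisfies all three hypotheses (Remark \ref{example}).

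\subsection{Main results}
We assume (W1)--(W3) throughout. The constants $c,C,\e_0>0$ depend only on $W$ and on the flow.

\begin{theorem}[Optimal Rate]\label{thm rate}
For $0<\e<\e_0$ there are initial data for which the solution $u_\e$ of \eqref{AC} satisfies
\[
c\,\e\le\|u_\e(\cdot,t)-\bar u(\cdot,t)\|_{L^1(\Omega)}\le C\e\qquad\text{for all }t\in[0,T].
\]
\end{theorem}

Away from $\Sigma(0)$ the data are the usual ones, namely $\zeta_{ij}(d/\e)$ up to an exponentially small truncation, with $d$ the signed distance. The lower bound holds for every map of bounded energy, so no choice of such data gives a better order.

To describe the data to which the upper bound applies, we need the energy of a junction. Suppose that the phases $1,2,3$ meet along $\Sigma$. Let $Y:\R^2\to\{a_1,a_2,a_3\}$ be the corresponding flat triod, with rays in the unit directions $\tau_1,\tau_2,\tau_3$. Set
\[
\bar\sigma=\sigma_{12}+\sigma_{23}+\sigma_{31},\qquad T_R=\{y\in\R^2:y\cdot\tau_k<R\text{ for }k=1,2,3\}.
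\]
Fix a small $\delta>0$ and put $\vartheta(v)=\min\{|v|^2,\delta^2\}$. For a map $U$ on the triangle $T_R$, let $\B(U)$ be the integral over $T_R$ of $\vartheta(U-Y)$ times the distance to the three rays.

\begin{theorem}[Energy of a Junction]\label{thm junction}
There is a finite number $\beta$ such that every $U\in H^1(T_R;\K)$, $R\ge1$, satisfies
\[
\int_{T_R}e(U)\ge\bar\sigma R+\beta-\frac CR-\frac{C}{R^2}\B(U).
\]
For every large $R$ there is $U_R$ with $\int_{T_R}e(U_R)\le\bar\sigma R+\beta+C/R$ and $\B(U_R)\le CR$.
\end{theorem}

These two assertions determine $\beta$. We regard $\beta$ as a locally constant function on $\Sigma$. For a map $u$ on $\Omega$ we set
\[
w=\dist(\cdot,\Gamma(t)),\qquad\B(u,t)=\int_\Omega w\,\vartheta(u-\bar u(\cdot,t)).
\]

\begin{theorem}[Stability to Second Order]\label{thm stability}
There is a positive weight $\varphi\in C^1(\Omega\times[0,T])$, depending only on the flow and equal to $1$ on $\Sigma(t)$, with the following property. For $0<\e<\e_0$ and any solution $u$ of \eqref{AC}, let
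\[
\Q(t)=\int_\Omega\varphi\,e_\e(u)-\int_{\Gamma(t)}\sigma\varphi\,d\H^{n-1}-\e\int_{\Sigma(t)}\beta\,d\H^{n-2},\qquad\B(t)=\B(u(\cdot,t),t).
\]
Then for all $t\in[0,T]$,
\begin{equation}\label{stability}
|\Q(t)|+\B(t)+\int_\Omega w^2e_\e(u)+\|u-\bar u\|_{L^1(\Omega)}^2\le C\big(\Q(0)_++\B(0)+\e^2\big).
\end{equation}
\end{theorem}

\begin{remark}[Scope]
The rate is $\e$ for all data with $\Q(0)_++\B(0)=O(\e^2)$, and it is $\e^{1/2}$ if this quantity is only $O(\e)$. We do not treat quadruple points, changes of topology, or the degenerate wells that are allowed in \cite{FM24}. We work on a torus to avoid conditions at infinity; any bounded cluster in $\R^n$ fits in a large one.
\end{remark}

\begin{remark}[Entire solutions]
Sandier and Sternberg \cite{SS23} used \cite{Nov23}, with the whole transition layer as the unassigned set, to bound the energy from below. The error in their geometric comparison is the square root of the area of that set. Entire solutions with a triple junction are constructed and described in \cite{BGS96,SS23,AG24,Gen26}. Theorem \ref{thm junction} concerns arbitrary maps, as the parabolic problem requires. We use no uniqueness, symmetry or spectral property of an entire solution.
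\end{remark}

\subsection{Idea of proof}
The proof of Theorem \ref{thm junction} resembles the scheme of \cite{Nov23}, although no theorem of that paper is invoked. One classifies the limits under rescaling, finds a polygon on whose boundary the configuration is one-dimensional, and cuts and pastes there. We slice by the triangles $\partial T_s$ and call a slice \emph{dry} if $U$ is close to $Y$ on it in an integral sense. A dry slice has energy at least $\bar\sigma$, up to an exponentially small error. If its excess is small, the region it encloses can be excised and completed to a competitor for $\beta$ at a cost proportional to that excess. This gives a differential inequality, which shows that the energy $\beta$ is used up within a fixed multiple of the radius of the last wet slice. The classification of blow-downs bounds this radius. The result is control on the first moment of the excess (Theorem \ref{coercivity}). Curvature and variable weights perturb the energy by a relative amount proportional to the distance from the junction, so the first moment is what is needed to absorb them.

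For the evolution we choose $\varphi$ so that $\Gamma(t)$ is critical for the $\varphi$-weighted area at each time. Near a junction with velocity $v$, the weight behaves like the factor $e^{v\cdot x}$ used for traveling waves \cite{FMc77}. The derivative of $\Q$ is then bounded by another functional $\Q'$ of the same type. The static lower bound, applied to $\Q$ minus a small multiple of $\Q'$, bounds $\Q'$ in terms of $\Q$, and Gronwall's lemma applies. Coupling a relative energy with a weighted bulk error in this way is taken from \cite{FLS20,FHLS20,FM24}. Subtracting a core energy is familiar from Ginzburg--Landau vortices \cite{BBH94,CJ98}.

\subsection{Organization of the paper}
Section \ref{sec prelim} fixes notation. Section \ref{sec dry} treats dry slices, excision and blow-downs, and Section \ref{sec junction} proves Theorem \ref{thm junction}. In Section \ref{sec curved} we transfer that theorem to curved clusters. Theorems \ref{thm rate} and \ref{thm stability} are proved in Section \ref{sec evolution}.

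\section{Notation and Preliminaries}\label{sec prelim}

\subsection{Notation}
We take $\delta$ so small that the balls $B_{2\delta}(a_i)$ are disjoint and $W\ge c|u-a_i|^2$ on them. For $u\in\K$,
\begin{equation}\label{wells}
W(u)+d_W(u,a_i)+|u-a_i|^2\le C\vartheta(u-a_i),\qquad|\nabla\vartheta(u-a_i)|\le C\sqrt{W(u)}.
\end{equation}
Projection onto $\K$ increases neither term of the energy, so by (W2) the paths $\zeta_{ij}$ lie in $\K$. They solve $\zeta''=W'(\zeta)$. Since they are minimizing and the wells are quadratic, they converge to the wells exponentially, together with their derivatives. We normalize them so that $\zeta_{ji}(\xi)=\zeta_{ij}(-\xi)$.

Until Section \ref{sec curved} we work in the plane with $\e=1$, and the index $k$ is taken modulo $3$. The directions $\tau_1,\tau_2,\tau_3$ are in counterclockwise order, and $\nu_k$ is $\tau_k$ rotated by $\pi/2$. Across the $k$-th ray, $\nu_k$ points from phase $k$ to phase $k+1$. We write $\sigma_k=\sigma_{k,k+1}$ and $\zeta_k=\zeta_{k,k+1}$. Thus
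\begin{equation}\label{balance}
\textstyle\sum_k\sigma_k\tau_k=\sum_k\sigma_k\nu_k=0,
\end{equation}
and the sectors of $Y$ have angles in $(0,\pi)$. Their bisectors divide the plane into three cones
\[
C_k=\{s\tau_k+\xi\nu_k:\ s\ge0,\ \xi\in sI_k\},
\]
where $I_k$ is a compact interval. We fix $\alpha>0$ with $[-2\alpha,2\alpha]\subset I_k$ for all $k$. On $C_k$ we use the orthonormal coordinates $(s,\xi)$. The sides of $\partial T_s$ are the segments $\{s\}\times sI_k$, and $|\xi|$ is the distance to the rays.

For $U\in H^1(T_R;\K)$ and $0<s\le R$ we set
\[
F(s)=F_U(s)=\int_{T_s}e(U)-\bar\sigma s,\qquad E_k(s)=\int_{sI_k}e(U)\,d\xi,\qquad D(s)=\int_{\partial T_s}\vartheta(U-Y).
\]
Then $F'=\sum_k(E_k-\sigma_k)$ almost everywhere, and $D$ is continuous. Since $Y$ does not depend on $s$ in $C_k$ and the intervals $sI_k$ increase, \eqref{wells} gives for $s<s'$
\begin{equation}\label{D increment}
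-C\mathcal I\le D(s')-D(s)\le C\mathcal I+C(s'-s),\qquad\mathcal I=\int_{T_{s'}\setminus T_s}\sqrt{W(U)}\,|\partial_sU|.
\end{equation}
Also $D(s)\le Cr+r^{-1}\int_{\partial T_s}|\xi|\vartheta(U-Y)$ for all $r>0$. Optimizing in $r$ gives
\begin{equation}\label{D bulk}
\int_0^RD(s)^2\,ds\le C\B(U).
\end{equation}

Let $\chi:\R\to[0,1]$ be smooth, even, supported in $(-\alpha,\alpha)$, and equal to $1$ on $[-3\alpha/4,3\alpha/4]$. For $h\in\R^3$ put $|h|=\max_k|h_k|$ and
\[
Z_h=Y+\chi(\xi/s)\big(\zeta_k(\xi-h_k)-Y\big)\qquad\text{on }C_k\setminus\{0\}.
\]
This map is $C^1$ away from the origin and takes values in $\K$. We fix $c_0>0$ so small that
\begin{equation}\label{tails}
|\zeta_k(\xi-h_k)-\zeta_k(\pm\infty)|+|\zeta_k'(\xi-h_k)|\le Ce^{-3c_0s}\quad\text{if }s\ge1,\ |h|\le\tfrac{\alpha s}2,\ \pm\xi\ge\tfrac{3\alpha s}4.
\end{equation}
For such $s$ and $h$, the maps $Z_h$ and $\zeta_k(\xi-h_k)$ differ on $\{s\}\times sI_k$ by at most $Ce^{-3c_0s}$, and so do their gradients. Moreover, for $\omega$ in a bounded subset of $H^1(sI_k)$, Taylor's formula and the equation for $\zeta=\zeta_k(\cdot-h_k)$ give
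\begin{equation}\label{taylor}
\Big|\int_{sI_k}\Big(\frac12|\zeta'+\omega'|^2+W(\zeta+\omega)\Big)\,d\xi-\sigma_k\Big|\le C\|\omega\|_{H^1(sI_k)}^2+Ce^{-2c_0s}.
\end{equation}
Indeed, the linear term equals the boundary term $[\zeta'\cdot\omega]$. In particular,
\begin{equation}\label{Z energy}
\Big|\int_{\partial T_s}e(Z_h)-\bar\sigma\Big|\le Ce^{-2c_0s}\qquad\text{if }s\ge1,\ |h|\le\alpha s/2.
\end{equation}

\subsection{Preliminaries}
We use the following compactness and lower semicontinuity theorem.

\begin{theorem}[Baldo \cite{Bal90}]\label{baldo}
Let $A\subset\R^2$ be a bounded Lipschitz domain, let $\e_j\to0$, and let $V_j\in H^1(A;\K)$ satisfy $\limsup_j\int_Ae_{\e_j}(V_j)\le E$. Then a subsequence converges in $L^1(A)$ to $\sum_la_l\mathbf 1_{S_l}$, where the $S_l$ partition $A$, have finite perimeter, and satisfy $\sum_{l<l'}\sigma_{ll'}\H^1(A\cap\partial^*S_l\cap\partial^*S_{l'})\le E$.
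\end{theorem}

The next lemma is standard, cf.\ \cite{Sch02}. It serves only to verify (W2) in examples.

\begin{lemma}\label{criterion}
Let $W\in C^2$ satisfy {\rm(W1)}. Suppose that the minimizer $\zeta$ of $J$ among paths from $a_i$ to $a_j$ is unique up to translation, and that the kernel of $-d^2/d\xi^2+W''(\zeta)$ in $L^2$ is spanned by $\zeta'$. Then {\rm(W2)} holds for this pair.
\end{lemma}

\begin{proof}
Let $J(v_p)\to\sigma_{ij}$, and translate so that $|v_p(0)-a_i|=\delta$. A subsequence converges locally uniformly to a nonconstant path $v$ joining two wells $a_l$ and $a_{l'}$, with $\sigma_{ij}\ge\sigma_{il}+J(v)+\sigma_{l'j}$. The strict triangle inequalities force $(l,l')=(i,j)$ and $J(v)=\sigma_{ij}$. So $v$ is a translate of $\zeta$, no energy is lost, and $v_p-v\to0$ in $H^1$. After a further small translation, $v_p-\zeta$ is orthogonal to $\zeta'$ in $L^2$ and tends to zero in $H^1$. The second variation is nonnegative and its essential spectrum is positive, so it is coercive in $H^1$ on the orthogonal complement of $\zeta'$. Taylor's formula gives $J(v_p)-\sigma_{ij}\ge c\|v_p-\zeta\|^2_{H^1}$ for large $p$. Hence no sequence can violate (W2) with constants tending to zero.
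\end{proof}

\begin{remark}[An example]\label{example}
Let $W=\frac12|u^3-1|^2$ on $\mathbb C$ and $G(u)=u-u^4/4$. If $\omega$ is the unit complex number in the direction of $G(a_j)-G(a_i)$, then
\[
J(v)=|G(a_j)-G(a_i)|+\frac12\int_\R\big|v'-\omega\overline{G'(v)}\big|^2.
\]
The wells are saddles of the planar system $v'=\omega\overline{G'(v)}$, and this system has an orbit from $a_i$ to $a_j$ \cite{ABC06}. Two such orbits would bound a region on whose boundary the harmonic function $\mathrm{Im}(\bar\omega G)$ is constant, so the orbit is unique. The kernel of the second variation consists of the decaying solutions of the linearized system, so it is one-dimensional. Thus Lemma \ref{criterion} applies.
\end{remark}

\section{Dry Slices and Classification of Blow-downs}\label{sec dry}

\subsection{Dry slices}
We say that $s$ is \emph{dry} for $U$ if $D(s)\le\theta s$, where $\theta>0$ is fixed in the next lemma. We measure the excess of a slice in two ways:
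\[
\lambda(s)=F'(s)+e^{-c_0s},\qquad
\mu(s)=\sum_k|E_k(s)-\sigma_k|+\int_{\partial T_s}|\partial_sU|^2+\int_{\partial T_s\cap\{|\xi|>\alpha s\}}e(U).
\]

\begin{lemma}[Resolution of a Dry Slice]\label{slice}
There are $\theta,\eta>0$ and $s_0\ge1$ such that, for every $U\in H^1(T_R;\K)$ and almost every dry $s\ge s_0$:
\begin{enumerate}[label=(\roman*)]
\item $\lambda(s)\ge\frac12\int_{\partial T_s}|\partial_sU|^2+\frac12e^{-c_0s}$;
\item if $\lambda(s)\le\eta$, there is $h$ with $|h|\le\alpha s/2$ and $\sum_k\|U(s,\cdot)-\zeta_k(\cdot-h_k)\|^2_{H^1(sI_k)}\le C\lambda(s)$;
\item $\mu(s)\le C\lambda(s)$ and $\int_{\partial T_s}\xi^2e(U)\le C\big(s^2\lambda(s)+D(s)^2+1\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step one}: We prove (i) and (ii). Let $L=\int_{\partial T_s}\big(\frac12|\partial_\xi U|^2+W(U)\big)-\bar\sigma$, so that
\[
\lambda=L+\frac12\int_{\partial T_s}|\partial_sU|^2+e^{-c_0s}.
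\]
If $L>\eta$ there is nothing to prove, so assume $L\le\eta$. The set $\partial T_s\cap\{|\xi|\ge\alpha s\}$ consists of three arcs $A_k$ around the vertices. Each has length at least $2\alpha s$, and $Y=a_k$ on $A_k$. Let $y_k$ minimize $|U-a_k|$ on $A_k$, and put $\epsilon_*=\sum_k|U(y_k)-a_k|^2$. Since $s$ is dry, $\epsilon_*\le C\theta$.

Cut $\partial T_s$ at the points $y_k$. Parametrize the piece from $y_k$ to $y_{k+1}$ by arclength, with parameter equal to $\xi$ on the $k$-th side. Extend $U$ from this piece to a path $v_k$ from $a_k$ to $a_{k+1}$, affinely on two unit intervals and then by constants. Then $\sum_k(J(v_k)-\sigma_k)\le L+C\epsilon_*$. If $\theta$ and $\eta$ are small, (W2) gives $h\in\R^3$ with
\begin{equation}\label{cut}
\sum_k\|v_k-\zeta_k(\cdot-h_k)\|_{H^1(\R)}^2\le C'(L+C\epsilon_*)\le C(\eta+\theta).
\end{equation}
By dryness, $|v_k-a_k|^2\le C\theta$ somewhere in $[-\alpha s/4,0]$, and $|v_k-a_{k+1}|^2\le C\theta$ somewhere in $[0,\alpha s/4]$. By \eqref{cut}, $\zeta_k(\cdot-h_k)$ is within $\delta$ of $a_k$ and of $a_{k+1}$ at these two points. Hence $|h_k|\le\alpha s/4+C\le\alpha s/2$ if $s_0$ is large. Now \eqref{tails} and \eqref{cut} give
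\[
2\alpha s\,\epsilon_*\le\sum_k\int_{A_k}|U-a_k|^2\le2C'(L+C\epsilon_*)+Ce^{-2c_0s}.
\]
For large $s_0$ we absorb $\epsilon_*$ on the left and find $0\le\epsilon_*\le2C'(L+\frac12e^{-c_0s})$. This proves (i), and shows that the left side of \eqref{cut} is at most $C\lambda$. The $k$-th side may contain parts of the neighboring pieces. On such a part both profiles are close to the same well by \eqref{tails}, so (ii) follows.

\medskip\noindent
\textit{Step two}: We prove (iii). If $\lambda>\eta$, the energy of the slice is at most $\bar\sigma+\lambda\le C\lambda$, and both bounds follow. Otherwise write $U(s,\cdot)=\zeta_k(\cdot-h_k)+\omega_k$ as in (ii). By \eqref{taylor} and (i), $|E_k-\sigma_k|\le C\lambda$. We also have the pointwise bound
\[
e(U)\le C\big(|\partial_sU|^2+|\omega_k|^2+|\omega_k'|^2+e^{-c|\xi-h_k|}\big),
\]
where by \eqref{tails} the last term can be replaced by $e^{-3c_0s}$ when $|\xi|>\alpha s$. It follows that $\mu\le C\lambda$ and $\int_{\partial T_s}\xi^2e(U)\le C(s^2\lambda+|h|^2+1)$. Finally,
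\[
c|h_k|-C\le\|\zeta_k(\cdot-h_k)-Y\|^2_{L^2(sI_k)}\le CD(s)+C.\qedhere
\]
\end{proof}

By (i), $F$ is almost increasing across dry slices:
\begin{equation}\label{monotone}
F(s)\le F(s')+Ce^{-c_0s}\qquad\text{if }s_0\le s\le s'\text{ and every point of }[s,s']\text{ is dry}.
\end{equation}

\subsection{Excision of the wet region}
For $R\ge1$ define
\[
\beta(R)=\inf\big\{F_U(R):\ U\in H^1(T_R;\R^m),\ U=Z_h\text{ on }\partial T_R\text{ for some }|h|\le\alpha R/2\big\}.
\]
By projection, the infimum is unchanged if we require values in $\K$. Extending a competitor by $Z_h$ and using \eqref{Z energy}, we find
\begin{equation}\label{beta monotone}
\beta(R')\le\beta(R)+Ce^{-c_0R}\qquad\text{for }R'\ge R.
\end{equation}
So $\beta(R)\le C$, and the limit $\beta=\lim_{R\to\infty}\beta(R)$ exists in $[-\infty,\infty)$.

\begin{lemma}[Excision]\label{excision}
There is $C_1\ge1$ with the following property. If $\rho\ge s_0$, every point of $[\rho,R]$ is dry for $U$, and $R'\ge R+1$, then
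\[
F(s)\ge\beta(R')-Ce^{-cs}\qquad\text{for }C_1\rho\le s\le R.
\]
\end{lemma}

\begin{proof}
Let $s\in[\rho,R]$ be such that Lemma \ref{slice} applies and $\lambda(s)\le\eta$. With $h$ from that lemma, $\omega=(U-Z_h)|_{\partial T_s}$ satisfies $\|\omega\|^2_{H^1(\partial T_s)}\le C\lambda(s)$. Keep $U$ on $T_s$, and for $y\in\partial T_{s'}$ with $s'>s$ replace it by
\[
Z_h(y)+(s+1-s')_+\,\omega(sy/s').
\]
For $s'\in(s,s+1)$, the derivative of this map in $s'$ has squared $L^2(\partial T_{s'})$ norm at most $C\lambda(s)$. By \eqref{taylor}, the energy of each such slice is therefore at most $\bar\sigma+C\lambda(s)$. For $s'>s+1$ we use \eqref{Z energy}. Since $e^{-c_0s}\le2\lambda(s)$, we obtain
\[
\beta(R')\le F(s)+C\lambda(s).
\]

Let $f(s)=\beta(R')-F(s)+c_0^{-1}e^{-c_0s}$. Then $f'=-\lambda<0$, and we have shown that $f\le C\lambda$ wherever $\lambda\le\eta$. Thus $f'\le-\min\{\eta,f/C\}$ almost everywhere on $[\rho,R]$. Also $f(\rho)\le C+\bar\sigma\rho$. So $f$ falls below a fixed constant within a distance $C\rho$, and its positive part decays exponentially from then on. This gives $f(s)\le Ce^{-cs}$ for $s\ge C_1\rho$.
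\end{proof}

\subsection{Classification of blow-downs}
By \eqref{balance}, every $h\in\R^3$ can be written uniquely as
\begin{equation}\label{split}
h_k=z\cdot\nu_k+\kappa,\qquad z\in\R^2,\ \kappa\in\R.
\end{equation}
The lines $\{y\cdot\nu_k=h_k\}$ are concurrent exactly when $\kappa=0$. Let $Y_h$ be the map equal on $C_k$ to $a_k$ for $\xi<h_k$ and to $a_{k+1}$ for $\xi>h_k$.

\begin{theorem}[Classification of Blow-downs]\label{blowdown}
Let $R_j\to\infty$ and let $U_j\in H^1(T_{2R_j};\K)$ satisfy $F_{U_j}(2R_j)\le o(R_j)$. Suppose that $U_j(R_j\,\cdot)\to Y_h$ in $L^1(T_2\setminus T_1)$, where $|h|\le\alpha/2$. Then $\kappa=0$ in \eqref{split}, $Y_h=Y(\cdot-z)$ outside $T_1$, and $U_j(R_j\,\cdot)\to Y(\cdot-z)$ in $L^1(T_2)$.
\end{theorem}

\begin{proof}
Let $\sum_la_l\mathbf 1_{S_l}$ be a subsequential limit given by Theorem \ref{baldo}, with interfaces $S_{ll'}=T_2\cap\partial^*S_l\cap\partial^*S_{l'}$. By \eqref{balance}, after an isometry the points in (W3) satisfy $q_k-q_{k+1}=\sigma_k\nu_k$. Writing $\nu_A$ for the outer normal of $A$, we have
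\[
2\bar\sigma\ge\sum_{l<l'}\sigma_{ll'}\H^1(S_{ll'})\ge\sum_{l<l'}\int_{S_{ll'}}(q_l-q_{l'})\cdot\nu_{S_l}=-\sum_l\int_{\partial T_2\cap\{Y_h=a_l\}}q_l\cdot\nu_{T_2}.
\]
Only the phases $k$ and $k+1$ occur on the $k$-th side of $T_2$, and $q_k\cdot\tau_k=q_{k+1}\cdot\tau_k$. So the last expression does not depend on $h$. Evaluating it on $Y$ shows that it equals $2\bar\sigma$, and hence equality holds throughout. By (W3), only the phases $1,2,3$ are present, and $\nu_{S_k}=\nu_k$ almost everywhere on $S_{k,k+1}$.

Extend the partition to $\R^2$ by $Y_h$. The outer normal of $S_k$ takes only the values $\nu_k$ and $-\nu_{k-1}$. Since $\tau_k\cdot\nu_{k-1}>0>\tau_{k-1}\cdot\nu_k$, the function $\mathbf 1_{S_k}$ is nondecreasing in the directions $\tau_k$ and $\tau_{k-1}$. Following lines in these directions to infinity, we find that up to null sets
\[
S_k\subset\{y\cdot\nu_k<h_k\}\cap\{y\cdot\nu_{k-1}>h_{k-1}\}.
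\]
If $\kappa\ne0$, the three numbers $y\cdot\nu_k-h_k$ have the same sign for $y$ near $z$. A neighborhood of $z$ is then covered by no phase, which is impossible. So $\kappa=0$. The three wedges above are now the sectors of $Y(\cdot-z)$, and the inclusions must be equalities.
\end{proof}

Convergence to $Y$ in $L^1$ can be upgraded to information on every slice.

\begin{lemma}[Drying]\label{drying}
Let $R_j\to\infty$, and let $U_j\in H^1(T_{R_j};\K)$ satisfy
\begin{equation}\label{near triod}
F_{U_j}(R_j)\le o(R_j),\qquad U_j(R_j\,\cdot)\to Y\ \text{ in }L^1(T_1).
\end{equation}
Then $\sup_{s\le R_j}D(s)=o(R_j)$.
\end{lemma}

\begin{proof}
We drop the index $j$. Since $\int_0^RD=o(R^2)$, the set of $s$ that are not dry has measure $o(R)$. Lemma \ref{slice}(i) then gives $\int_{T_R}\frac12|\partial_\xi U|^2+W(U)\ge\bar\sigma R-o(R)$, so that $\int_{T_R}|\partial_sU|^2=o(R)$. By \eqref{D increment} and the Cauchy--Schwarz inequality, $|D(s)-D(s')|\le C|s-s'|+o(R)$ uniformly in $s$ and $s'$. Together with $\int_0^RD=o(R^2)$, this proves the lemma.
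\end{proof}

If $R\ge s_0$ is dry for $U\in H^1(T_R;\K)$, the \emph{wetting radius} $\rho$ of $U$ is the least $\rho\ge s_0$ such that every point of $[\rho,R]$ is dry. By Lemma \ref{drying}, condition \eqref{near triod} implies that $\rho_j=o(R_j)$.

\section{Proof of Theorem \ref{thm junction}}\label{sec junction}

\begin{proposition}[Finiteness of $\beta$]\label{finite}
The number $\beta$ is finite. For every large $S$ there are $V_S\in H^1(T_{2S};\K)$ and $\kappa_S\in\R$ with the following properties as $S\to\infty$:
\begin{enumerate}[label=(\roman*)]
\item on $C_k\cap(T_{2S}\setminus T_{S/2})$, the map $V_S$ is within $Ce^{-cS}$ of $\zeta_k(\xi-\kappa_S)$ in $C^1$;
\item $\kappa_S=o(S)$, and $V_S(S\,\cdot)\to Y$ in $L^1(T_1)$;
\item $|F_{V_S}(S)-\beta|\le Ce^{-cS}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step one}: We recenter an almost optimal competitor. For large $R$, take a competitor $U$ for $\beta(R)$ with values in $\K$ and $F_U(R)\le\beta(R)+e^{-R}$. Extend it to $\R^2$ by $Z_h$. Decompose $h$ as in \eqref{split}, so that $|z|+|\kappa|\le CR$. Put
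\[
S=C_2R,\qquad V_S=U(\cdot+z),\qquad\kappa_S=\kappa,
\]
where $C_2$ is a large fixed constant. Outside $T_{S/4}$, the map $U$ equals $\zeta_k(y\cdot\nu_k-h_k)$ on the half-strip $\{y\cdot\tau_k>0,\ |y\cdot\nu_k|\le\alpha S/8\}$. Off these three half-strips it is within $Ce^{-cS}$ of $Y$ in $C^1$. This gives (i).

The symmetric difference of $T_S+z$ and $T_S$ lies outside $T_{S/4}$. In the $k$-th half-strip these two triangles end at $y\cdot\tau_k=S+z\cdot\tau_k$ and at $y\cdot\tau_k=S$. So the energies of $U$ in them differ by $\sum_k\sigma_kz\cdot\tau_k+O(e^{-cS})$. The sum vanishes by \eqref{balance}, and with \eqref{Z energy} we obtain
\begin{equation}\label{recenter}
F_{V_S}(S)=\beta(R)+O(e^{-cR}).
\end{equation}
Since $F_U(2R)\le C$, Theorem \ref{blowdown} applies along every sequence $R\to\infty$ for which $h/R$ converges. This gives (ii).

\medskip\noindent
\textit{Step two}: By (ii), \eqref{recenter} and Lemma \ref{drying}, the wetting radius of $V_S$ in $T_S$ is $o(R)$. For large $R$ we may therefore apply Lemma \ref{excision} on $T_{R/4}$ with $R'=R/2$. Together with \eqref{monotone} and \eqref{recenter}, it yields
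\[
\beta(R/2)\le F_{V_S}(R/4)+Ce^{-cR}\le F_{V_S}(S)+Ce^{-cR}\le\beta(R)+Ce^{-cR}.
\]
Summing over the radii $2R,4R,8R,\dots$ gives $\beta\ge\beta(R)-Ce^{-cR}>-\infty$. With \eqref{beta monotone} and \eqref{recenter}, this proves (iii).
\end{proof}

\begin{proposition}[Size of the Wet Region]\label{radius}
Let $U_j$ satisfy \eqref{near triod}. Dropping the index $j$, set
\[
X=(F(R)-\beta)_+,\qquad\ell=1+\sqrt{RX}+\min_{[R/2,R]}D.
\]
Then $\rho=O(\ell)$ as $j\to\infty$. For large $j$ we have $F(R)\ge\beta-Ce^{-cR}$ and
\begin{equation}\label{tail}
\int_s^R\lambda\le X+Ce^{-cs},\qquad\int_s^R\sqrt\lambda\le C\sqrt{RX}+Ce^{-cs}\qquad\text{for }C_1\rho\le s\le R.
\end{equation}
\end{proposition}

\begin{proof}
We know that $\rho=o(R)$. Letting $R'\to\infty$ in Lemma \ref{excision} gives $F(s)\ge\beta-Ce^{-cs}$ on $[C_1\rho,R]$. This yields the bound on $F(R)$ and the first inequality in \eqref{tail}. The second follows from the first by the Cauchy--Schwarz inequality on the intervals $[2^is,2^{i+1}s]\cap[s,R]$.

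By Lemma \ref{slice}(i), on almost every dry slice
\[
\int_{\partial T_s}\sqrt{W(U)}\,|\partial_sU|\le(\bar\sigma+\lambda)^{1/2}(2\lambda)^{1/2}\le C(\sqrt\lambda+\lambda).
\]
For large $j$ we have $X\le R$, and so $X\le\ell$. Hence the first inequality in \eqref{D increment}, together with \eqref{tail}, gives
\begin{equation}\label{D bound}
D(s)\le C\ell\qquad\text{for }C_1\rho\le s\le R/2.
\end{equation}

Suppose that $\rho/\ell\to\infty$ along a subsequence, and put $r=C_1\rho$. By \eqref{monotone}, $F(2r)\le\beta+X+C=o(r)$. By \eqref{D bound}, $U(r\,\cdot)\to Y$ in $L^1(T_2\setminus T_1)$. Theorem \ref{blowdown} with $h=0$ gives convergence in $L^1(T_2)$. Lemma \ref{drying}, applied on $T_{2r}$, then gives $\sup_{s\le2r}D(s)=o(\rho)$. So every point of $[\rho/2,R]$ is eventually dry. Since $\rho\to\infty$, this contradicts the definition of $\rho$.
\end{proof}

We now prove the lower bound of Theorem \ref{thm junction} in a stronger form, which involves the first moment of the excess:
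\[
\M(U)=\int_0^Rs\,\mu(s)\,ds+\frac1R\int_{T_R}\xi^2e(U).
\]

\begin{theorem}[Coercivity at a Junction]\label{coercivity}
For $R\ge1$ and $U\in H^1(T_R;\K)$,
\[
F(R)-\beta\ge\frac cR\M(U)-\frac C{R^2}\B(U)-\frac CR.
\]
\end{theorem}

\begin{proof}
For $r\le R$, the contribution of $T_r$ to $\M(U)$ is at most
\begin{equation}\label{crude}
Cr\Big(r+\int_{T_r}e(U)\Big).
\end{equation}
Suppose that the theorem fails for $U_j$ and $R_j$ with $c=1/j$ and $C=j$. We drop the index. By \eqref{crude} with $r=R$,
\[
\Big(1-\frac Cj\Big)\int_{T_R}e(U)+\frac j{R^2}\B(U)+\frac jR\le\Big(\bar\sigma+\frac Cj\Big)R+\beta.
\]
Therefore $R\to\infty$, $F(R)\le o(R)$, and $\B(U)=o(R^3)$. By \eqref{D bulk}, condition \eqref{near triod} holds, and the number $\ell$ of Proposition \ref{radius} satisfies
\[
\ell^2\le C\big(1+RX+\B(U)/R\big).
\]
By \eqref{crude} and \eqref{monotone}, the contribution of $T_{C_1\rho}$ to $\M(U)$ is at most $C\rho(\rho+X)=O(\ell^2)$. By Lemma \ref{slice}(iii), \eqref{tail} and \eqref{D bulk}, the remaining contribution is at most
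\[
C\int_{C_1\rho}^Rs\lambda\,ds+\frac CR\int_0^R(D^2+1)\,ds\le C\big(1+RX+\B(U)/R\big).
\]
So $\M(U)\le K(1+RX+\B(U)/R)$ with $K$ independent of $j$. Since $X\le F(R)-\beta+Ce^{-cR}$, this contradicts the choice of $U_j$ for large $j$.
\end{proof}

The next proposition completes the proof of Theorem \ref{thm junction}.

\begin{proposition}[Almost Optimal Junctions]\label{competitor}
For every large $R$ there is $U_R\in H^1(T_R;\K)$ with $U_R=Z_0$ on $\partial T_R$ and
\[
F_{U_R}(R)\le\beta+C/R,\qquad\B(U_R)\le CR,\qquad\M(U_R)\le C.
\]
\end{proposition}

\begin{proof}
\textit{Step one}: We show that $\kappa_S$ and the wetting radius $\rho_S$ of $V_S$ in $T_S$ stay bounded as $S\to\infty$. Proposition \ref{radius} applies to $V_S$ along any sequence $S\to\infty$, with $X\le Ce^{-cS}$ and $D(S)\le C(1+|\kappa_S|)$. Thus $\rho_S=O(1+|\kappa_S|)$. Integrating $\partial_sV_S$ from $s$ to $S$, and using Lemma \ref{slice}(i), \eqref{tail} and Proposition \ref{finite}(i), we find
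\begin{equation}\label{straight}
\|V_S(s,\cdot)-\zeta_k(\cdot-\kappa_S)\|_{L^2(sI_k)}\le Ce^{-cs}\qquad\text{for }C_1\rho_S\le s\le S.
\end{equation}
Suppose that $|\kappa_S|\to\infty$ along a sequence on which the sign of $\kappa_S$ is constant. Choose $K\ge2/\alpha$ so large that $r=K|\kappa_S|\ge C_1\rho_S$. Then $r=o(S)$, and $F_{V_S}(2r)\le C$ by \eqref{monotone}. By \eqref{straight}, $V_S(r\,\cdot)\to Y_h$ in $L^1(T_2\setminus T_1)$ with $h=\pm(1,1,1)/K$. This contradicts Theorem \ref{blowdown}.

\medskip\noindent
\textit{Step two}: Let $R=2S$. Choose a function $\kappa(s)$ which equals $\kappa_S$ on $[S,S+1]$, vanishes at $2S$, and satisfies $|\kappa'|\le C/S$. Let $Z$ be the map equal to $Z_{\kappa(s)(1,1,1)}$ on $\partial T_s$ for $S\le s\le2S$. Define $U_R$ as $V_S$ on $T_S$, as $Z$ outside $T_{S+1}$, and as $(S+1-s)V_S+(s-S)Z$ in between.

By \eqref{taylor} and Proposition \ref{finite}(i), every slice with $s>S$ has energy at most $\bar\sigma+C/S^2$. So $F_{U_R}(R)\le\beta+C/R$. By step one and \eqref{straight}, $\int_{\partial T_s}|\xi|\,|U_R-Y|^2\le C$ for all $s\le R$, and hence $\B(U_R)\le CR$. The bound on $\M(U_R)$ now follows from Theorem \ref{coercivity}.
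\end{proof}

\section{Resolution of the Energy near a Curved Cluster}\label{sec curved}

In this section the time is fixed and omitted from the notation. All constants are uniform in $t\in[0,T]$. We take $\alpha$ small enough for every component of $\Sigma$.

\subsection{Collars and admissible pairs}
Extend each sheet slightly past its boundary, and let $\nu$ be its unit normal and $H\nu$ its mean curvature vector. Nearby points have the form $x+d\nu(x)$, and we extend $\nu$ to be independent of $d$. The volume element is $\mathsf j(x,d)\,d\H^{n-1}(x)\,dd$, where $\mathsf j(x,0)=1$ and $\partial_d\mathsf j(x,0)=-H$.

Let $s(x)$ be the intrinsic distance to the boundary of the sheet, with $s=\infty$ if there is none. The \emph{collar} of the sheet is the set of points $x+d\nu(x)$ with $x$ in the unextended sheet and $|d|\le\alpha\min\{s(x),r_1\}$. Put $w_\Sigma=\min\{1,\dist(\cdot,\Sigma)\}$. We fix $r_1$ so small that the collars meet only along $\Sigma$ and $w$ is comparable to $|d|$ in them. Outside the collars, $w\ge c\,w_\Sigma$.

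\begin{definition}
Let $g$ be a continuous function and $M$ a Borel field of symmetric matrices on $\Omega$. The pair $(g,M)$ is \emph{$A$-admissible} if $|g|+|M|\le A$ and:
\begin{enumerate}[label=(A\arabic*)]
\item in each collar, $g\,\mathsf j$ does not depend on $d$, and $M\nu=0$;
\item $|g(x)-g(p)|+|M(x)\mathsf n|\le A|x-p|$ for all $x\in\Omega$, $p\in\Sigma$ and unit vectors $\mathsf n\perp T_p\Sigma$.
\end{enumerate}
For such a pair we set
\[
\Q_{g,M}(u)=\int_\Omega\Big(g\,e_\e(u)+\e\sum_{i,j}M_{ij}\,\partial_iu\cdot\partial_ju\Big)-\int_\Gamma\sigma g\,d\H^{n-1}-\e\int_\Sigma\beta g\,d\H^{n-2}.
\]
\end{definition}

Here $|M|$ is the operator norm. Note that $\Q_{g,M}$ is linear in $(g,M)$.

We straighten the cluster near a component $\Sigma'$ of $\Sigma$ as follows. Label its phases $1,2,3$. For $p\in\Sigma'$, let $O(p):\R^2\to(T_p\Sigma)^\perp$ be the isometry that takes each $\tau_k$ to the inner conormal of the $k$-th sheet. Let $x_k(p,s)$ be the geodesic in that sheet which starts at $p$ in the conormal direction. Orient $\nu$ from phase $k$ to phase $k+1$, and set
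\[
\Phi^k(p,s\tau_k+\xi\nu_k)=x_k(p,s)+\xi\,\nu(x_k(p,s)).
\]
Each $\Phi^k$ is smooth, and $\Phi^k(p,y)=p+O(p)y$ up to quadratic terms in $y$. Let $\pi_1,\pi_2,\pi_3$ be a smooth $0$-homogeneous partition of unity on $\R^2\setminus\{0\}$, with $\pi_k=1$ on $C_k\cap\{|\xi|\le\alpha s\}$. Then
\[
\Phi(p,y)=\sum_k\pi_k(y)\Phi^k(p,y)
\]
is a $C^1$ diffeomorphism near $\Sigma'\times\{0\}$, and its differential is within $C|y|$ of the isometry $\mathrm{Id}\oplus O(p)$. Moreover $\bar u\circ\Phi=Y$, and $w\circ\Phi$ is comparable to $|\xi|$.

\subsection{Lower and upper bounds}

\begin{theorem}[Lower Bound]\label{static}
Let $(g,M)$ be $A$-admissible, with $g\ge1/A$ and $|M|\le g/4$. Then for all small $\e$ and all $u\in H^1(\Omega;\K)$,
\[
\Q_{g,M}(u)\ge c\int_\Omega w^2e_\e(u)-C\big(\B(u)+\e^2\big),
\]
with constants that depend also on $A$.
\end{theorem}

\begin{proof}
Let $r_0\ll r_1$ be chosen below. We divide $\Omega$ into three kinds of regions: the tubes $\Phi(\Sigma'\times T_{r_0})$, the slabs $\{s(x)\ge r_0,\ |d|\le\alpha r_0\}$ inside the collars, and the remainder. The remainder does not meet $\Gamma$, and the integrand there is at least $\frac g2e_\e(u)\ge cw^2e_\e(u)$.

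\medskip\noindent
\textit{Step one}: We treat a tube. Let $\Q_{\rm tube}$ be its contribution to the three terms of $\Q_{g,M}$. Put
\[
v=u\circ\Phi,\qquad R=r_0/\e,\qquad U_p(y)=v(p,\e y).
\]
With respect to $d\H^{n-2}(p)\,dy$, the integrand is
\[
\tilde g\,e_\e^y+\e\,\mathsf q(\nabla_pv)+\e\,\mathsf r(\nabla v),\qquad e^y_\e=\frac\e2|\nabla_yv|^2+\frac{W(v)}\e.
\]
Here $\tilde g$ is $g\circ\Phi$ times the Jacobian of $\Phi$, the quadratic form $\mathsf q$ is uniformly positive definite, and the quadratic form $\mathsf r$ collects the remaining terms. By (A2), $|\tilde g-g(p)|+|\mathsf r|\le C|y|$.

On $C_k\cap\{|\xi|\le\alpha s\}$ we have $\partial_\xi\Phi=\nu$, and this unit vector is orthogonal to the other coordinate directions. So by (A1), $\mathsf r$ does not involve $\partial_\xi v$ there, and $\tilde g$ equals a function $g_k(p,s)$ independent of $\xi$. The part of $\int_\Gamma\sigma g$ in the tube is $\sum_k\sigma_k\iint g_k\,ds\,d\H^{n-2}$. For fixed $p$, with $E_k$ computed for $U_p$,
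\begin{align*}
\int_{T_{r_0}}\tilde g\,e_\e^y-\sum_k\sigma_k\int_0^{r_0}g_k\,ds
&=\e g(p)F_{U_p}(R)+\sum_k\int_0^{r_0}\big(g_k-g(p)\big)\big(E_k(s/\e)-\sigma_k\big)\,ds\\
&\quad+\sum_k\int_{T_{r_0}\cap C_k\cap\{|\xi|>\alpha s\}}(\tilde g-g_k)\,e^y_\e.
\end{align*}
The last two sums are bounded in absolute value by $C\e^2\M(U_p)$. Set $\mathcal T=\e\iint\mathsf q(\nabla_pv)$. The integral of $\e|\mathsf r(\nabla v)|$ is at most $Cr_0\mathcal T+C\e^2\int_{\Sigma'}\M(U_p)$. Therefore
\begin{equation}\label{tube}
\Big|\Q_{\rm tube}-\mathcal T-\e\int_{\Sigma'}g(p)\big(F_{U_p}(R)-\beta\big)\Big|\le C_*r_0\mathcal T+C_*\e^2\int_{\Sigma'}\M(U_p),
\end{equation}
where $C_*$ does not depend on $r_0$. For almost every $p$, Theorem \ref{coercivity} gives
\[
\e\big(F_{U_p}(R)-\beta\big)\ge\frac c{r_0}\e^2\M(U_p)-\frac C{r_0^2}\e^3\B(U_p)-\frac C{r_0}\e^2.
\]
Fix $r_0$ so small that $C_*r_0\le\frac12$ and $c/(Ar_0)\ge C_*+1$. Since $\e^3\int_{\Sigma'}\B(U_p)\le C\B(u)$, we obtain
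\[
\Q_{\rm tube}\ge\frac12\mathcal T+\e^2\int_{\Sigma'}\M(U_p)-C\big(\B(u)+\e^2\big).
\]
Finally, $\int_{T_{r_0}}\xi^2e^y_\e\le r_0\e^2\M(U_p)$. So the first two terms control the integral of $w^2e_\e(u)$ over the tube.

\medskip\noindent
\textit{Step two}: We treat a slab. Let $d_0=\alpha r_0$ and $e_\e^d=\frac\e2|\partial_du|^2+W(u)/\e$. By (A1) and $|M|\le g/4$, the integrand times $\mathsf j$ is at least $g(x)e_\e^d+c\e|\nabla^\top u|^2$, where $\nabla^\top$ is the part of the gradient orthogonal to $\nu$. Let $i$ be the phase on the side $d<0$, and put $\psi=d_W(u,a_i)$ and $\bar\psi=\sigma\mathbf 1_{\{d>0\}}$. Then $|\partial_d\psi|\le e^d_\e$, and $|\psi-\bar\psi|\le C\vartheta(u-\bar u)$ by \eqref{wells}. On almost every normal segment,
\[
\int_{-d_0}^{d_0}\Big(1-\frac{d^2}{d_0^2}\Big)e_\e^d\ge\int_{-d_0}^{d_0}\Big(1-\frac{d^2}{d_0^2}\Big)\partial_d\psi=\int_{-d_0}^{d_0}\frac{2d}{d_0^2}\psi\ge\sigma-C\int_{-d_0}^{d_0}|d|\,\vartheta(u-\bar u).
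\]
Multiplying by $g(x)$ and integrating in $x$ gives the desired inequality on the slab.
\end{proof}

\begin{proposition}[Prepared Data]\label{data}
If $(g,0)$ is $A$-admissible and $g\ge1/A$, then for small $\e$ there is $u\in H^1(\Omega;\K)$ with $\Q_{g,0}(u)\le C\e^2$ and $\B(u)\le C\e^2$.
\end{proposition}

\begin{proof}
We use the regions of the previous proof. In each tube set $u(\Phi(p,y))=U_R(y/\e)$, with $R=r_0/\e$ and $U_R$ from Proposition \ref{competitor}. In a slab where $\nu$ points from phase $i$ to phase $j$, set $u=\bar u+\chi(d/r_0)(\zeta_{ij}(d/\e)-\bar u)$. In the remainder set $u=\bar u$. The traces agree because $U_R=Z_0$ on $\partial T_R$.

In a tube we have $\mathcal T=0$, so \eqref{tube} and Proposition \ref{competitor} give $\Q_{\rm tube}\le C\e^2$. By (A1), the contribution of a slab is $O(e^{-c/\e})$. The bound on $\B(u)$ follows from $\e^3\B(U_R)\le C\e^2$ and the exponential convergence of $\zeta_{ij}$.
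\end{proof}

\section{Proof of Theorems \ref{thm rate} and \ref{thm stability}}\label{sec evolution}

\begin{lemma}[Weight and Velocity]\label{weight}
There are a positive function $\varphi$ and a vector field $B$, both $C^1$ on $\Omega\times[0,T]$, with the following properties. Put $g'=\partial_t\varphi+\dive(\varphi B)$ and $b=B-\nabla\log\varphi$.
\begin{enumerate}[label=(\roman*)]
\item The flow of $B$ transports $\Gamma(t)$ and $\bar u(\cdot,t)$, and $\varphi=1$ on $\Sigma(t)$.
\item The pairs $(\varphi,0)$ and $(g',-\varphi\,\sym\nabla B)$ are $A$-admissible, with $A$ independent of $t$.
\item $|b|\le Cw_\Sigma$ everywhere, and $|b\cdot\nu|\le Cw$ in the collars.
\item $\frac d{dt}\int_{\Gamma(t)}\sigma\varphi=\int_{\Gamma(t)}\sigma g'$ and $\frac d{dt}\int_{\Sigma(t)}\beta=\int_{\Sigma(t)}\beta g'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step one}: We define the fields near one sheet. Parametrize $\Sigma(t)$ by maps $p(\cdot,t)$ on $\Sigma(0)$ whose velocity $v=\partial_tp$ is normal to $\Sigma(t)$. Parametrize the sheet over a fixed manifold by maps $\gamma(\cdot,t)$ which, near the boundary, are the geodesic coordinates $x_k(p(\cdot,t),s)$. To obtain such a parametrization, patch the velocity of these coordinates with $H\nu$ by a cutoff in $s$ and integrate. Extend $\gamma$ slightly past the boundary. Choose a smooth function $f$ on the moving sheet such that, on the boundary, $f=0$ and $\partial_sf=v\cdot\partial_s\gamma$. Define
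\[
\mathsf X=\gamma+d\nu,\qquad B^\gamma\circ\mathsf X=\partial_t\mathsf X,\qquad\varphi^\gamma\circ\mathsf X=e^f/\mathsf j.
\]

The time derivative of the metric pulled back by $\mathsf X$ is the pullback of $2\,\sym\nabla B^\gamma$. At all times $\partial_d\mathsf X$ is a unit vector orthogonal to the other coordinate directions. Hence $(\sym\nabla B^\gamma)\nu=0$. On $\Sigma$ the same is true of $\partial_s\mathsf X$, so $\sym\nabla B^\gamma$ annihilates $(T_p\Sigma)^\perp$ there.

The pullback of $\varphi^\gamma dx$ is the product of $e^f$, the area element of $\gamma$, and $dd$. Its time derivative is the pullback of $\big(\partial_t\varphi^\gamma+\dive(\varphi^\gamma B^\gamma)\big)dx$. Neither density depends on $d$. This gives (A1) for both pairs, and the first identity in (iv).

Over the unextended sheet we have $B^\gamma\cdot\nu=H$ and $\nu\cdot\nabla\log\varphi^\gamma=-\partial_d\log\mathsf j=H+O(d)$. On $\Sigma$ we have $H=v\cdot\nu$, so the choice of $f$ gives
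\begin{equation}\label{jets}
\varphi^\gamma=1,\qquad\nabla\varphi^\gamma=v=B^\gamma,\qquad\partial_t\varphi^\gamma=-|v|^2\qquad\text{on }\Sigma.
\end{equation}
It follows that $\partial_t\varphi^\gamma+\dive(\varphi^\gamma B^\gamma)=\dive B^\gamma=\mathrm{div}_\Sigma\,v$ on $\Sigma$. This gives the second identity in (iv).

\medskip\noindent
\textit{Step two}: We patch the fields. Along a component of $\Sigma$, the three maps $\mathsf X=\Phi^k(p(\cdot,t),y)$ have the same value and the same differential at $y=0$, for all $t$. So the three fields $B^\gamma$ agree to first order in $(x,t)$ along $\Sigma$. By \eqref{jets}, so do the three weights $\varphi^\gamma$.

The collars approach $\Sigma$ inside disjoint cones. We can therefore choose cutoffs $\pi^\gamma\ge0$, smooth away from $\Sigma$ and supported where $B^\gamma$ is defined, such that $\pi^\gamma=1$ on the collar of $\gamma$ and
\[
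\sum_\gamma\pi^\gamma\le1,\qquad\sum_\gamma\pi^\gamma=1\ \text{ near }\Sigma,\qquad|\nabla_{x,t}\pi^\gamma|\le C/w_\Sigma.
\]
Set $B=\sum\pi^\gamma B^\gamma$ and $\varphi=1+\sum\pi^\gamma(\varphi^\gamma-1)$. Near $\Sigma$, for each adjacent sheet, the differences $B-B^\gamma$ and $\varphi-\varphi^\gamma$ are $O(w_\Sigma^2)$, and their first derivatives are $O(w_\Sigma)$. So $B$ and $\varphi$ are $C^1$, and (A2) and the bound $|b|\le Cw_\Sigma$ follow from step one. In each collar the fields are those of step one, which gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm stability}]
Take $\varphi$ and $B$ from Lemma \ref{weight}, so that $\Q(t)=\Q_{\varphi,0}(u(\cdot,t))$. By Theorem \ref{static}, we can fix $\Lambda$ such that
\begin{equation}\label{relative}
\mathcal E:=\Q+\Lambda(\B+\e^2)\ge c\int_\Omega w^2e_\e(u)+\B+\e^2.
\end{equation}
In particular $|\Q|\le C\mathcal E$. By parabolic regularity, $\mathcal E$ is continuous on $[0,T]$ and locally absolutely continuous on $(0,T]$.

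\medskip\noindent
\textit{Step one}: We differentiate $\Q$. Let $P_i=\e\,\partial_tu\cdot\partial_iu$ and $\mathsf K_{ij}=\e\,\partial_iu\cdot\partial_ju$. Equation \eqref{AC} gives
\[
\partial_te_\e=-\e|\partial_tu|^2+\dive P,\qquad\dive(\mathsf K-e_\e I)=P.
\]
Test the first identity with $\varphi$ and the second with $\varphi B$. Writing $\dot u=\partial_tu+B\cdot\nabla u$, we obtain
\[
\frac d{dt}\int_\Omega\varphi e_\e=\int_\Omega\big(g'e_\e-\varphi\,\nabla B:\mathsf K\big)-\e\int_\Omega\varphi\,\dot u\cdot(\dot u-b\cdot\nabla u).
\]
Let $b^\top=b-(b\cdot\nu)\nu$ in the collars, and $b^\top=0$ elsewhere. By Lemma \ref{weight}(iii), and since $w\ge c\,w_\Sigma$ outside the collars, $|b-b^\top|\le Cw$. So the last term is at most
\[
-\frac\e2\int_\Omega\varphi|\dot u|^2+\e\int_\Omega\varphi|b^\top\cdot\nabla u|^2+C\int_\Omega w^2e_\e.
\]
Put $M'=\varphi(b^\top\otimes b^\top-\sym\nabla B)$. The pair $(g',M')$ is admissible by Lemma \ref{weight}(ii) and (iii). By Lemma \ref{weight}(iv) and \eqref{relative},
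\begin{equation}\label{dQ}
\frac{d\Q}{dt}\le\Q_{g',M'}(u)-\frac\e2\int_\Omega\varphi|\dot u|^2+C\mathcal E.
\end{equation}
For a small fixed $\delta'>0$, the pair $(\varphi-\delta'g',-\delta'M')$ satisfies the hypotheses of Theorem \ref{static}. By linearity, $\Q-\delta'\Q_{g',M'}(u)\ge-C(\B+\e^2)$. Therefore
\begin{equation}\label{closing}
\Q_{g',M'}(u)\le C\mathcal E.
\end{equation}

\medskip\noindent
\textit{Step two}: We differentiate $\B$. Along trajectories of $B$ the map $\bar u$ is constant. Since $B$ is Lipschitz and transports $\Gamma$, the derivative of $w$ along trajectories is bounded by $Cw$. Changing variables by the flow of $B$ and using \eqref{wells}, we find
\[
\frac{d\B}{dt}\le C\B+C\int_\Omega w\sqrt{W(u)}\,|\dot u|\le\frac{\e}{2\Lambda}\int_\Omega\varphi|\dot u|^2+C\mathcal E.
\]
Together with \eqref{dQ} and \eqref{closing}, this gives $\mathcal E'\le C\mathcal E$. Hence $\mathcal E(t)\le C\mathcal E(0)$, which bounds the first three terms in \eqref{stability}.

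\medskip\noindent
\textit{Step three}: It remains to show that $\|u-\bar u\|_{L^1}^2\le C\mathcal E$. We use the bound $|\{w<r\}|\le Cr$. The set $\{|u-\bar u|\ge\delta\}$ has measure at most $Cr+C\B/r$ for every $r>0$, and so at most $C\sqrt\B$. On its complement, $|u-\bar u|\le C\sqrt{W(u)}$. Since $\int_\Omega e_\e\le C(1+\mathcal E)$ and $\e^2\le\mathcal E$,
\[
\Big(\int_\Omega\sqrt{W(u)}\Big)^2\le\int_\Omega(w+\e)^2\frac{W(u)}\e\ \int_\Omega\frac\e{(w+\e)^2}\le C\int_\Omega(w^2+\e^2)\,e_\e\le C\mathcal E.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm rate}]
Take the initial data from Proposition \ref{data} with $g=\varphi(\cdot,0)$. The upper bound is then \eqref{stability}.

For the lower bound we use only that $\int_\Omega e_\e(u_\e)\le C$. Fix $t$ and a slab between phases $i$ and $j$. On a family of its normal segments of $\H^{n-1}$-measure at least $c$, we have $\e\int|\partial_du_\e|^2\le C$. On each of them $|u_\e(d)-u_\e(-d)|\le\frac12|a_i-a_j|$ for $0<d<c\e$, and hence
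\[
|u_\e-\bar u|(d)+|u_\e-\bar u|(-d)\ge\tfrac12|a_i-a_j|.
\]
Integrating gives $\|u_\e-\bar u\|_{L^1(\Omega)}\ge c\e$.
\end{proof}

\begin{thebibliography}{DFWW26}

\bibitem[ABC06]{ABC06} N.~D. Alikakos, S.~I. Betel\'u, and X. Chen. Explicit stationary solutions in multiple well dynamics and non-uniqueness of interfacial energy densities. \emph{European J. Appl. Math.} 17 (2006).

\bibitem[AG24]{AG24} N.~D. Alikakos and Z. Geng. On the triple junction problem without symmetry hypotheses. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem[Bal90]{Bal90} S. Baldo. Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990).

\bibitem[BBH94]{BBH94} F. Bethuel, H. Brezis, and F. H\'elein. \emph{Ginzburg--Landau Vortices}. Birkh\"auser, 1994.

\bibitem[BGS96]{BGS96} L. Bronsard, C. Gui, and M. Schatzman. A three-layered minimizer in $\R^2$ for a variational problem with a symmetric three-well potential. \emph{Comm. Pure Appl. Math.} 49 (1996).

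\bibitem[BM98]{BM98} K. Brakke and F. Morgan. Instability of the wet X soap film. \emph{J. Geom. Anal.} 8 (1998).

\bibitem[BR93]{BR93} L. Bronsard and F. Reitich. On three-phase boundary motion and the singular limit of a vector-valued Ginzburg--Landau equation. \emph{Arch. Ration. Mech. Anal.} 124 (1993).

\bibitem[CJ98]{CJ98} J.~E. Colliander and R.~L. Jerrard. Vortex dynamics for the Ginzburg--Landau--Schr\"odinger equation. \emph{Int. Math. Res. Not.} (1998).

\bibitem[DFWW26]{DFWW26} Z. Dai, H. Fu, H. Wang, and W. Wang. Asymptotics for two-dimensional parabolic vectorial Allen--Cahn systems. arXiv:2609.27596.

\bibitem[DGK14]{DGK14} D. Depner, H. Garcke, and Y. Kohsaka. Mean curvature flow with triple junctions in higher space dimensions. \emph{Arch. Ration. Mech. Anal.} 211 (2014).

\bibitem[dMS95]{dMS95} P. de Mottoni and M. Schatzman. Geometrical evolution of developed interfaces. \emph{Trans. Amer. Math. Soc.} 347 (1995).

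\bibitem[FHLS20]{FHLS20} J. Fischer, S. Hensel, T. Laux, and T.~M. Simon. The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions. arXiv:2003.05478.

\bibitem[FLS20]{FLS20} J. Fischer, T. Laux, and T.~M. Simon. Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies. \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem[FM24]{FM24} J. Fischer and A. Marveggio. Quantitative convergence of the vectorial Allen--Cahn equation towards multiphase mean curvature flow. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 41 (2024). arXiv:2203.17143.

\bibitem[FMc77]{FMc77} P.~C. Fife and J.~B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. \emph{Arch. Ration. Mech. Anal.} 65 (1977).

\bibitem[Gen26]{Gen26} Z. Geng. Classification of minimizing solutions to a two-dimensional Allen--Cahn system. arXiv:2607.19671.

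\bibitem[HL21]{HL21} S. Hensel and T. Laux. Weak-strong uniqueness for the mean curvature flow of double bubbles. arXiv:2108.01733.

\bibitem[Ilm93]{Ilm93} T. Ilmanen. Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature. \emph{J. Differential Geom.} 38 (1993).

\bibitem[LM94]{LM94} G. Lawlor and F. Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.} 166 (1994).

\bibitem[LS18]{LS18} T. Laux and T.~M. Simon. Convergence of the Allen--Cahn equation to multiphase mean curvature flow. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem[LT26]{LT26} T. Laux and K. Takasao. Convergence of a vector-valued Allen--Cahn system to Brakke's multiphase mean curvature flow. arXiv:2608.26842.

\bibitem[Nov23]{Nov23} M. Novack. Regularity for minimizers of a planar partitioning problem with cusps. arXiv:2305.11865.

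\bibitem[Sae09]{Sae09} M. S\'aez Trumper. Relaxation of the flow of triods by curve shortening flow via the vector-valued parabolic Allen--Cahn equation. \emph{J. Reine Angew. Math.} 634 (2009). arXiv:0706.3299.

\bibitem[Sch02]{Sch02} M. Schatzman. Asymmetric heteroclinic double layers. \emph{ESAIM Control Optim. Calc. Var.} 8 (2002).

\bibitem[SS23]{SS23} \'E. Sandier and P. Sternberg. Allen--Cahn solutions with triple junction structure at infinity. arXiv:2305.13474.

\end{thebibliography}

\end{document}
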